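# White noise on the geodesics of the Brownian map: the second-order limit of first-passage percolation on random triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assign independent weights, bounded above and below, to the edges of a uniform triangulation of the sphere of size $n$. Curien and Le Gall proved that the first-passage distance equals a constant $\mathbf c_0$ times the graph distance, up to an error $o(n^{1/4})$. We find the scaling limit of this error, viewed as a field indexed by pairs of vertices. Rescaled by $n^{-1/8}$, it converges jointly with the triangulation to the integral of a white noise along the geodesics of the Brownian map. This noise is new randomness: it is Gaussian conditionally on the Brownian map. The convergence holds jointly for all pairs in a uniform sample, and uniformly along the interiors of all geodesics. The proof combines a discrete confluence theorem, a renormalization argument, and a measure-preserving surgery that refreshes the noise on one geodesic segment without changing anything else at the macroscopic scale.

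## 1 Introduction

The Brownian map describes distances in many large random planar maps [LG13, Mie], and it is insensitive to local changes in the way distances are measured. This is a law of large numbers for the whole metric. The present paper proves the corresponding fluctuation theorem.

**Modified distances.** Let $\mathcal T_n$ be a uniform rooted type I triangulation of the sphere with $n+1$ vertices, with graph distance $d_{\rm gr}$. Its edges carry i.i.d. weights in $[\kappa,1]$, where $\kappa>0$, and we assume that the weights are not a.s. constant. Let $d_{\rm fpp}$ be the associated first-passage distance. Curien and Le Gall [CLG, Theorem 1] found a constant $\mathbf c_0\in[\kappa,1]$ such that
$$F(x,y):=d_{\rm fpp}(x,y)-\mathbf c_0\,d_{\rm gr}(x,y)$$
satisfies
$$n^{-1/4}\sup_{x,y}|F(x,y)|\longrightarrow0\quad\text{in probability.}\tag{1}$$
Set $R=(n/3)^{1/4}$ and let $\mu_n$ be the uniform measure on vertices. By [LG13] and [CLG, Theorem 6],
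$$(\mathsf V(\mathcal T_n),R^{-1}d_{\rm gr},\mu_n)\longrightarrow(\mathbf m_\infty,D^*,\mu)\tag{2}$$
in distribution for the Gromov–Hausdorff–Prokhorov topology, where the limit is the Brownian map.

**The limiting field.** Conditionally on $\mathbf m_\infty$, let $W$ be a white noise with respect to the one-dimensional Hausdorff measure $\mathcal H^1$. This is the centered Gaussian process, indexed by Borel sets of finite length, with
$$\mathbb E[W(A)W(A')\mid\mathbf m_\infty]=\mathcal H^1(A\cap A').$$
Let $X_1,X_2,\dots$ be independent points with law $\mu$, and let $\Gamma^{ij}$ be the a.s. unique geodesic from $X_i$ to $X_j$. Let $x^n_1,x^n_2,\dots$ be independent uniform vertices of $\mathcal T_n$.

**Theorem 1.** *There is a constant $\sigma\in(0,\infty)$, depending only on the law of the weights, such that for every $k$*
$$\big(R^{-1/2}F(x_i^n,x_j^n)\big)_{i,j\le k}\ \xrightarrow[n\to\infty]{(d)}\ \big(\sigma\,W(\Gamma^{ij})\big)_{i,j\le k},$$
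*jointly with the convergence (2) of the spaces marked at these $k$ points.*

Informally,
$$d_{\rm fpp}(x,y)=\mathbf c_0\,d_{\rm gr}(x,y)+\sigma R^{1/2}\int_{[x,y]}dW+o(R^{1/2}).$$
Geodesics of the Brownian map overlap, so the field has nontrivial correlations, which are determined by the geometry. The noise itself is independent of that geometry, although the weights are attached to the very graph that produces $\mathbf m_\infty$.

**Uniform results.** The same noise describes all geodesics at once. In a metric space, call a pair of points *$\delta$-inner* if both lie on one geodesic, at distance at least $\delta$ from its ends. Let $\mathcal I_\delta$ be the compact set of $\delta$-inner pairs of $\mathbf m_\infty$. It follows from work of Miller and Qian [MQ] that such pairs are joined by a unique geodesic $[y,y']$, and that $W([y,y'])$ has a version which is continuous on $\mathcal I_\delta$ (Section 7).

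Let $\mathcal I^n_\delta$ be the set of pairs of vertices of $\mathcal T_n$ that lie on one geodesic, for either $d_{\rm gr}$ or $d_{\rm fpp}$, at graph distance at least $\delta R$ from its ends.

**Theorem 2.** *The weighted triangulations and $(\mathbf m_\infty,W)$ can be coupled so that the convergence of Theorem 1 holds a.s., inside a common metric space, and so that for every $\delta>0$*
$$\sup_{(z,z')\in\mathcal I^n_\delta}\big|R^{-1/2}F(z,z')-\sigma W([y,y'])\big|\longrightarrow0\quad\text{in probability,}$$
*where $(y,y')$ is a pair of $\mathcal I_\delta$ nearest to $(z,z')$.*

Along the way we obtain a bound for arbitrary pairs.

**Theorem 3.** *For all $\varepsilon,p>0$, with probability $1-O(n^{-p})$,*
$$|F(x,y)|\le n^{\varepsilon}\,d_{\rm gr}(x,y)^{1/2}\quad\text{for all }x,y\in\mathsf V(\mathcal T_n).$$

Thus the supremum in (1) is $n^{1/8+o(1)}$.

**Comparison with earlier work.** The law of large numbers (1) has been extended to quadrangulations and general maps by Lehéricy [Leh], and to simple triangulations and cubic planar graphs by Stufler [Stu] and by Albenque, Fusy and Lehéricy [AFL]. These results concern the first-order term. On $\mathbb Z^2$, fluctuations are expected to be non-Gaussian with exponent $1/3$ [ADH]. Gaussian fluctuations occur in thin cylinders [CD], and the variance is linear in hyperbolic groups [BM].

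Here the mechanism is the confluence of geodesics, discovered in the Brownian map by Le Gall [LG10] and strengthened in [AKM, MQ]. Those continuum results only give information at precision $o(R)$ on $\mathcal T_n$. We need confluence at precision $o(R^{1/2})$, between geodesics of two different metrics.

**Limitations.** We do not remove the factor $n^\varepsilon$ in Theorem 3, and so we do not identify the limit of $F$ at exceptional endpoints of geodesics. We also do not treat the dual and Eden distances of [CLG].

### Ideas of proofs and methods

We use Krikun's skeleton decomposition [Kri], in the form developed in [CLG]. Section 2 introduces a plane made of i.i.d. layers, similar in spirit to the quadrangulation rooted on a geodesic studied in [Die, Mou].

In Section 3 we show that a path which descends through the layers without wasting time is trapped by a critical branching process with immigration. The immigrants die quickly, so the path is pinned to a graph geodesic at most levels, at a distance much smaller than the time it may waste.

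Section 4 turns this gain into a contraction from one scale to the next and proves Theorem 3. Section 5 constructs $\sigma$. It uses a block decomposition, as in [CD], and a variance bound by orthogonal projections, as in [NP]. Section 6 proves the discrete confluence theorem and the tightness of $F$ along geodesics.

Section 7 identifies the limit. The fluctuation along a segment is a function of a thin tube of small trees of the skeleton. We exchange these trees with others taken from a nearby reservoir. This preserves the law of $\mathcal T_n$ exactly and replaces the fluctuation by an independent one. In the limit it changes neither the Brownian map nor the fluctuations elsewhere.

*Conventions.* The *length* of a path is its number of edges, and "within distance" refers to $d_{\rm gr}$. Constants $C$ may depend on the weight law and on parameters that have been fixed. Events hold *with overwhelming probability* in $N$ if they fail with probability $O(N^{-p})$ for every $p$.

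We use the following almost sure properties of the Brownian map.

* **(B1)** It is homeomorphic to the sphere [LGP]. The measure $\mu$ has full support and gives no mass to geodesics, and each $\Gamma^{ij}$ is unique [LG10].
* **(B2)** An interior point of a geodesic to $X_1$ has only one geodesic to $X_1$ ([LG10]; see [AKM, Sections 1.3 and 2.2]).
* **(B3)** Let $\eta:[0,T]\to\mathbf m_\infty$ be any geodesic, $0<s<t<T$ and $\varepsilon>0$. Every geodesic with endpoints close enough to $\eta(s)$ and $\eta(t)$ contains $\eta[s+\varepsilon,t-\varepsilon]$, and is contained in $\eta$ apart from two end pieces of length $\varepsilon$ [MQ]. This is needed only for Theorem 2.

## 2 Skeleton decomposition and layered models

### 2.1 The layered plane and the cylinders

Let $\theta$ be the critical offspring law of [CLG, Lemma 2]. The associated Galton–Watson process $Y$, started from $q$ under $\mathbb P_q$, satisfies
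$$\mathbb E_q[x^{Y_t}]=\Big(1-\big(t+(1-x)^{-1/2}\big)^{-2}\Big)^q.\tag{3}$$
In particular
$$\mathbb P_1(Y_t>0)=(t+1)^{-2},\qquad \mathbb P_q(Y_t=1)=\frac{q\,(1-(t+1)^{-2})^{q-1}}{(t+1)^3}\le \frac Ct .\tag{4}$$
Formula (3) also gives $\mathbb E_q[(1-u)^{Y_t}-1+uY_t]\le 2qtu^{3/2}+q^2u^2$. Taking $u=2/y$, we get for $y\ge2$
$$\mathbb P_q(Y_t\ge y)\le C\,(qt\,y^{-3/2}+q^2y^{-2}).\tag{5}$$

A *cell* has a top edge $uu'$ and a bottom path from $w$ to $w'$, whose number of edges has law $\theta$. It consists of the triangle $uu'w'$ and of a slot, bounded by $uw$, $uw'$ and the bottom path, and filled by a Boltzmann triangulation. The cell carries the weights of all its edges, except those of the bottom path and of the right side $u'w'$. It owns $u$ and the inner vertices of the slot.

The *layered plane* is built from i.i.d. cells indexed by $(i,t)\in\mathbb Z^2$. The top edge of cell $(i,t)$ joins $(i,t)$ to $(i+1,t)$ on *line* $t$. The cells of *layer* $t$ are glued side by side, and their bottom paths form line $t+1$, with the left side of cell $(0,t)$ ending at $(0,t+1)$. Levels increase downwards. The layers $\ge0$ form the lower half-plane triangulation of [CLG, Section 3.2].

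From a vertex $x$ of a line, following left sides of cells gives the *vertical geodesic* $\gamma^x$, called the left-most geodesic in [CLG]. We write $\gamma^x_t$ for its vertex on line $t$, and $\gamma_t=(0,t)$. Two properties will be used repeatedly.

* If the vertex $x$ of line $t$ is a function of the layers $<t$, then the layers $\ge t$ seen from $\gamma^x$ are independent of the layers $<t$. They have the law of the layers $\ge0$ seen from $\gamma$.
* The edges of a line are the roots of i.i.d. Galton–Watson trees of cells.

A path cannot jump over a line. So if it ends below line $t$, its part after the last visit to line $t$ lies in the layers $\ge t$.

A *block* is the union of the trees rooted at $Q$ consecutive edges of a line $t$. Its *sides* are the two vertical geodesics that bound it. It is *$\ell$-crossable* if its sides are joined inside the block by a path of length at most $\ell$, possibly zero, at levels at most $t+\ell$.

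The *cylinder* of perimeter $q$ is a block of $q$ trees rooted on line $0$, with its sides glued to form $\gamma$. We denote its law by $\mathbb P_q$ and the length of its line $t$ by $Y_t$.

**Lemma 1.** *A block of $Q$ trees is $\ell$-crossable with probability at most $C\exp(-Q/(C\ell^2))$.*

*Proof.* By [CLG, Proposition 15] there is an integer $K$ such that, for all $\ell\geq1$, the vertices $(0,0)$ and $(K\ell^2,0)$ are at distance at least $4\ell$ in the half-plane with probability at least $1/2$. If the block between them is $\ell$-crossable, they are within distance $3\ell$. A block of $Q$ trees contains $\lfloor Q/(K\ell^2)\rfloor$ independent blocks of this size, and a crossing must cross each of them. ∎

Consider a path of length at most $\ell$ in the layers $\ge t$, starting on line $t$ between two blocks. By planarity it cannot reach their outer sides unless one of the blocks is $\ell$-crossable. The same holds in a cylinder, by lifting the path to the universal cover. When neither block is crossable, such paths therefore see the same environment in the plane and in any cylinder containing the same trees.

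### 2.2 Hulls

As in [CLG, Section 2.1], we view $\mathcal T_n$ as a triangulation of the $1$-gon. This only affects edges at the root vertex $\rho$ and changes $d_{\rm fpp}$ by at most $1$, which we ignore.

Let $o\neq\rho$ be a uniform vertex and $d=d_{\rm gr}(\rho,o)$. For $r<d$, the hull $B_r^\bullet(\mathcal T_n)$ is the ball of radius $r$ together with the components of its complement that do not contain $o$. With a marked vertex on its boundary, it is the union of the first $r$ layers of a cylinder with $Y_r=1$. Line $t$ is at distance $r-t$ from $\rho$.

For the infinite triangulation $\mathcal T_\infty$ and a uniform mark, [CLG, Lemma 4 and its proof] give
$$\mathbb P(B^\bullet_r(\mathcal T_\infty)\in E)=\sum_{q\ge1}\frac{h(q)}{h(1)}\,\mathbb P_q(E,\,Y_r=1),\qquad h(q)=4^{-q}\binom{2q}q\asymp q^{-1/2},\tag{6}$$
and the terms with $q>Mr^2$ contribute at most $Ce^{-M/5}$.

If a hull $\mathrm t$ has $N+1$ vertices, then by [CLG, Lemma 22]
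$$\mathbb P(B_r^\bullet(\mathcal T_n)=\mathrm t)\le C\Big(\frac n{n-N}\Big)^{3/2}\mathbb P(B_r^\bullet(\mathcal T_\infty)=\mathrm t).\tag{7}$$
Conversely, the proof of [CLG, Theorem 2] shows that for every $\zeta>0$ there are $M$ and $C$ such that, for all large $r$ and all $E$,
$$\mathbb P(B_r^\bullet(\mathcal T_\infty)\in E)\le\zeta+C\,\mathbb P(B_r^\bullet(\mathcal T_{Mr^4})\in E).\tag{8}$$

**Lemma 2.** *Fix $\eta,b\in(0,1)$. If $E$ depends only on the first $t=\lfloor(1-\eta)r\rfloor$ layers, then*
$$\mathbb P\big(r<d,\ B_r^\bullet(\mathcal T_n)\in E,\ \#B_r^\bullet(\mathcal T_n)\le(1-b)n\big)\le C\sup_q\mathbb P_q(E,\,Y_t>0)^{1/2}.$$

*Proof.* Let $p=\sup_q\mathbb P_q(E,Y_t>0)$. The Markov property and (4) give $\mathbb P_q(E,Y_r=1)\le Cp/r$. By (6) and (7), the left side is at most $C(\sqrt M\,p+e^{-M/5})$. Take $M=\lceil1/p\rceil$. ∎

### 2.3 First-order results in the plane

In the layered plane, set $\tau(a,b)=d_{\rm fpp}(\gamma_a,\gamma_b)$ and $\tau_m=\tau(0,m)$. These variables are stationary and subadditive. An optimal path has length at most $(b-a)/\kappa$, so $\tau(a,b)$ depends only on the layers within $(b-a)/\kappa$ of $a$.

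For $x$ on line $t$, let $S(x;m)$ be the least weight of a path from $x$ to line $t+m$ in the layers $t,\dots,t+m-1$. Set $S_m=\min_{0\le i\le m^2}S((i,0);m)$. For any path, $x_t$ denotes its last visit to line $t$.

**Proposition 3.**

*(i) In probability, $\tau_n/n\to\mathbf c_0$ and $(\mathbf c_0-S_n/n)^+\to0$.*

*(ii) Fix $K\ge4$, $\delta>0$ and $\varepsilon_n\to0$, and let $n=Km$. With probability tending to $1$, every path in the layers $\ge0$ from the segment $[0,n^2]\times\{0\}$ to line $n$, of weight at most $(\mathbf c_0+\varepsilon_n)n$, satisfies*
$$d_{\rm gr}(x_{3m},\gamma^{x_m}_{3m})\le\delta n.$$

*Proof.* Let $A=\lceil4/\kappa\rceil$. Let $\mathcal N_n$ be the union of the paths of length at most $An$ that start from the segment and lie in the layers $\ge0$. We record its weights, levels and vertical edges. Suppose that events $E_n$, determined by $\mathcal N_n$, have probability at least $4\zeta$ along a subsequence. We first show that they are also seen in finite triangulations.

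Let $Q$ be a large integer and $3Qn^2<q\le4Qn^2$. By Lemma 1, with $\mathbb P_q$-probability at least $3\zeta$, the neighborhood of the segment in the cylinder is a copy of a configuration in $E_n$. Markov's inequality, and (3) with $x=1-n^{-2}$, give
$$\mathbb P_q(Y_{An}\notin[n^2,Q^2n^2])\le\zeta.$$
For $p$ in this interval, $\mathbb P_p(Y_{An}=1)\ge1/(Cn)$. Now sum (6) over $q$, with $r=2An$, and use (8). For a suitable $M$, a configuration in $E_n$ appears at the top of $B_r^\bullet(\mathcal T_{Mr^4})$ with probability bounded below. Balls that lie in $\mathcal N_n$ and avoid line $0$ are unchanged in this copy.

Apply this to the events $\{S_n<(\mathbf c_0-\varepsilon)n\}$ and $\{|\tau(a,a+n)-\mathbf c_0n|>\varepsilon n\}$, with $a=\lceil2n/\kappa\rceil$. In both cases we contradict (1). This proves (i).

If (ii) fails, then with probability bounded below the triangulation contains a path violating (ii). By (1),
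$$d_{\rm gr}(x_0,x_m)+d_{\rm gr}(x_m,x_{3m})+d_{\rm gr}(x_{3m},x_n)\le n+o(n).$$
So each term equals the difference of the distances to $\rho$, up to $o(n)$. Moreover $x_{3m}$ and $\gamma_{3m}^{x_m}$ are equidistant from $\rho$ and more than $\delta n$ apart.

The degree of $\rho$ is tight, so this configuration still has probability bounded below when $\rho$ is replaced by a uniform vertex. Passing to the limit in (2), we find an interior point of a geodesic to $X_1$ with two distinct geodesics to $X_1$. This contradicts (B2). ∎

## 3 Estimates for descending paths

The results of this section hold in the plane and, uniformly in $q$, in the cylinders. In a cylinder, all events concerning line $J$ are intersected with $\{Y_J>0\}$.

Fix levels $t_0<\dots<t_N<J$ and positive integers $r_0,\dots,r_{N-1}$. A *chain* is a sequence $y_0=\gamma_{t_0},y_1,\dots,y_N$, where $y_k$ is on line $t_k$ and is joined to $y_{k+1}$ by a path of length at most $r_k$ in the layers $\ge t_k$.

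**Lemma 4.** *The probability that some chain satisfies $\gamma^{y_N}_J\ne\gamma_J$ is at most*
$$C\sum_{k<N}\Big(\frac{r_k}{J-t_k}\Big)^{3/2}.$$

*Proof.* Put $u_k=J-t_k$ and $Q_k=\lceil r_k^{3/2}u_k^{1/2}\rceil$. We define intervals $I_k$ of the lines $t_k$, starting from $I_0=\{\gamma_{t_0}\}$. Add $Q_k$ edges on each side of $I_k$, and let $I_{k+1}$ be the interval between the vertical geodesics from the ends of the enlarged interval. The interval $I_k$ depends only on the layers $<t_k$, so the added edges carry i.i.d. trees.

If, for each $k$, neither added block is $r_k$-crossable, then every chain has $y_k\in I_k$ for all $k$. Every edge of $I_N$ descends from an added edge. So if no added tree reaches line $J$, all vertical geodesics from $I_N$ pass through $\gamma_J$. By Lemma 1 and (4), one of these conditions fails with probability at most
$$\sum_k\Big(Ce^{-Q_k/(Cr_k^2)}+\frac{2Q_k}{u_k^2}\Big)\le C\sum_k(r_k/u_k)^{3/2}.$$

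In a cylinder, at most $2Q_k$ edges may remain outside $I_k$. In that case add them all and stop. The event $Y_J>0$ then forces an added tree to reach line $J$, which has already been counted. ∎

Let $\sqrt n\le H\le n$. Consider a path from a line $\le t_0$ to a line $\ge t_0+n$, any edge weights in $[\kappa,1]$, and any $c\in[\kappa,1]$. Let $f(t)$ be the weight of the path up to its last visit $x_t$ to line $t$, minus $ct$. We call the path *$H$-regular* on $[t_0,t_0+n]$ if
$$-H\Big(\frac{t'-t}n\Big)^{1/4}\le f(t')-f(t)\le H\qquad\text{for } t_0\le t<t'\le t_0+n.\tag{9}$$

**Proposition 5.** *Let $\varepsilon=H/n$ and let $g\ge1$ be an integer, with $g\le t_0$ in the case of a cylinder. There is a random set $\mathcal B$ of levels, depending only on the unweighted layers between $t_0-g$ and $t_0+n+C(g+H)$, such that*
$$\mathbb E[\#\mathcal B]\le C(g+\varepsilon^{1/64}n)$$
*and the following holds. Every $H$-regular path with $d_{\rm gr}(x_{t_0},\gamma_{t_0})\le g$ satisfies*
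$$d_{\rm gr}(x_J,\gamma_J)\le C\varepsilon^{1/32}H$$
*for all but $C\varepsilon^{1/16}n$ levels $J\in[t_0,t_0+n]\setminus\mathcal B$.*

*Proof.* Shift the levels so that $t_0=0$. We may assume that $\varepsilon$ is small. Set
$$w=\lceil\varepsilon^{1/2}n\rceil,\quad g_1=\lceil H\rceil,\quad g_2=\lceil\varepsilon^{1/16}H\rceil,\quad s=\lceil\varepsilon^{1/32}H\rceil,\quad h=2\varepsilon^{1/8}H.$$
By (9), increments of $f$ over at most $w$ levels are at least $-h$. The numbers $f(J)-f(J-w)+h$, for $w\le J\le n$, are therefore nonnegative. By telescoping, their sum is at most $wH+nh\le4\varepsilon^{1/8}nH$.

Hence $f(J)-f(J-w)\le g_2$ for all but $4\varepsilon^{1/16}n$ values of $J$. For the remaining values, every increment of $f$ inside $[J-w,J]$ is at most $g_2+2h\le5g_2$.

For each $J\ge w$ we apply Lemma 4 with the following steps:

* one step from $-g$ to $0$, with length bound $2g$;
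* steps of $g_1$ levels from $0$ to $J-w$, with length bound $\lceil2g_1/\kappa\rceil$;
* steps of $g_2$ levels from $J-w$ to $J-s$, with length bound $\lceil6g_2/\kappa\rceil$.

The last step of each group may be shorter. Let $\mathcal B$ consist of the levels $J<w$ and of those for which the event of Lemma 4 occurs. For $J\ge w$,
$$\mathbb P(J\in\mathcal B)\le C\Big(\frac g{J+g}\Big)^{3/2}+C\Big(\frac{g_1}w\Big)^{1/2}+C\Big(\frac{g_2}s\Big)^{1/2}.$$
Summing over $J$ gives the bound on $\mathbb E[\#\mathcal B]$.

The part of the path from $x_t$ to $x_{t'}$ lies in the layers $\ge t$ and has length at most $(t'-t+f(t')-f(t))/\kappa$. So for the values of $J$ retained above, $\gamma_{-g}$ followed by the last visits to the chosen lines is a chain. If $J\notin\mathcal B$, then $x_{J-s}$ is at distance $s$ from $\gamma_J$. It is also within distance $(s+5g_2)/\kappa$ of $x_J$. ∎

## 4 Concentration of passage times

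### 4.1 A contraction between scales

For a random variable $Z$, set
$$\|Z\|=\inf\{b>0:\ \mathbb P(|Z|>be^x)\le e^{-x^2}\text{ for all }x\ge1\}.$$
This quantity is homogeneous and monotone in $|Z|$, and $\mathbb E|Z|\le C\|Z\|$. Adding a constant $u$ increases it by at most $|u|$. If $Z_n$ is uniformly bounded and tends to $0$ in probability, then $\|Z_n\|\to0$.

**Lemma 6.** *Fix $D\geq1$ and $\chi'\in(1/2,1)$, and let $K$ be large. If $(\xi_j)$ is a $D$-dependent sequence of at most $K$ centered variables with $\|\xi_j\|\le1$, then*
$$\mathbb P\Big(\Big|\sum\xi_j\Big|>K^{\chi'}e^x\Big)\le K^{-4}e^{-x^2-x}\qquad(x\ge1).$$

*Proof.* Suppose that $x\ge(\log K)^2$. On this event, either some $|\xi_j|$ exceeds $e^{x+1}$, or more than $D+1$ of them exceed $e^x/K$. In the second case two independent ones do. The probability is thus at most $Ke^{-(x+1)^2}+K^2e^{-2(x-\log K)^2}$.

Suppose that $x<(\log K)^2$. Put $\zeta=(\chi'-1/2)/3$ and truncate the variables at $e^xK^\zeta$. This changes the sum with probability at most $Ke^{-(x+\zeta\log K)^2}$, and changes its mean by $O(1)$. Hoeffding's inequality on each residue class modulo $D+1$ bounds the remaining probability by $C\exp(-K^{4\zeta}/C)$. ∎

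Define
$$Z_m(c)=\max\big(|\tau_m-cm|,\ cm-S_m\big).$$

**Proposition 7.** *For every $\chi\in(1/2,1)$, we have $\|Z_m(\mathbf c_0)\|\le Cm^\chi$ for all powers of two $m$.*

*Proof.* All scales in this proof are powers of two.

*Step 1: a running time constant.* Let $\nu_m=\mathbb E\tau_m/m$, which decreases to $\mathbf c_0$. With the convention $\nu_{1/2}=\nu_1$, set
$$\alpha_m=\|Z_m(\nu_m)\|+m(\nu_{m/2}-\nu_m),\qquad b_n=1\vee\max_{m\le n}\alpha_mm^{-\chi}.$$
Proposition 3(i) gives $\alpha_m=o(m)$, and hence $b_nn^\chi=o(n)$.

Fix $\chi'\in(1/2,\chi)$ and a large $K$. Put $m=n/K$ and $c=\nu_m$. For $s\le m$, summing a geometric series gives $0\le\nu_s-c\le Cb_ns^{\chi-1}$. Therefore
$$\|Z_s(c)\|\le a\,(s/m)^\chi\quad(s\le m),\qquad\text{where } a=C_1b_nm^\chi=o(n).\tag{10}$$
We will show that, for $K$ large and then $n$ large,
$$\|Z_n(c)\|\le CK^{\chi'}a,\tag{11}$$
where $C$ and $C_1$ do not depend on $K$.

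This suffices. Indeed $\nu_n\le\nu_{n/2}\le c$ and $n(c-\nu_n)\le\mathbb EZ_n(c)$, so (11) gives
$$\alpha_n\le CK^{\chi'-\chi}b_nn^\chi\le\tfrac12b_nn^\chi.$$
Thus $b_n$ is eventually constant. Then $\nu_m-\mathbf c_0=O(m^{\chi-1})$, and the proposition follows.

*Step 2: reduction to $S_n$.* Since $\tau_n\le\sum_{j<K}\tau(jm,(j+1)m)$, Lemma 6 bounds $\|(\tau_n-cn)^+\|$ as required.

For the lower tail, let $Q=\lceil C_2x^2\rceil$. Choose $C_2$ so that a block of $Qn^2$ trees is $\lceil3n/\kappa\rceil$-crossable with probability at most $e^{-x^2}/20$. Except with probability $e^{-x^2}/10$, an optimal path for $\tau_n$ meets line $0$ only between the vertical geodesics from $(\pm Qn^2,-\lceil n/\kappa\rceil)$. That interval has mean length $2Qn^2$ and depends only on the layers $<0$. Hence
$$\mathbb P(cn-\tau_n>u)\le e^{-x^2}/10+(1+2Q)\,\mathbb P(cn-S_n>u).$$
It follows that $\|(cn-\tau_n)^+\|\le C\|(cn-S_n)^+\|$. It remains to prove that
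$$\mathbb P\big(cn-S_n>2K^{\chi'}ae^x\big)\le e^{-x^2}\qquad(x\ge1).\tag{12}$$

Let $I_t$ be the interval of line $t$ between the vertical geodesics from $(-Qn^2,0)$ and $((Q+1)n^2,0)$. Its length is a Galton–Watson process with mean at most $3Qn^2$. Except with probability $e^{-x^2}/10$, an optimal path $\pi$ for $S_n$ meets each line $t$ only in $I_t$. We work on this event.

*Step 3: the case $x\ge(\log K)^2$.* Let $\Lambda_j=\max_{y\in I_{jm}}(cm-S(y;m))$, so that $cn-S_n\le\sum_{j<K}\Lambda_j$. On the event in (12), either some $\Lambda_j$ exceeds $ae^{x+1}$, or at least six of them exceed $ae^x/K$.

The first event has probability at most $K(1+3QK^2)e^{-(x+1)^2}$.

For the second, (5) shows that some $I_{jm}$ is longer than $e^{3x^2/4}n^2$ with probability at most $CKQ^2e^{-9x^2/8}$. When $I_{jm}$ is not that long, the probability that $\Lambda_j>ae^x/K$, given the layers $<jm$, is at most
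$$(1+K^2e^{3x^2/4})\,e^{-(x-\log K)^2}\le e^{-x^2/5}.$$
Since $\Lambda_j$ depends only on the layers $<(j+1)m$, six such events occur with probability at most $K^6e^{-6x^2/5}$. For large $K$, each of these three bounds is at most $e^{-x^2}/10$. This proves (12) in this range.

*Step 4: the case $1\le x\le(\log K)^2$.* Here $K$ is fixed and $Q$ takes finitely many values. We may therefore discard events whose probability tends to $0$ as $n\to\infty$. We may also assume that $S_n<cn$. Let $f$ be the function associated with $\pi$ and $c$. Then $f(0)\ge0>f(n)=S_n-cn$.

For $v\ge1$, let $U_v$ be the event that
$$S(y;s)-cs\ge-e^vK^{1/2}a\,(s/m)^{1/4}$$
for all $s\le m$, all $t\in s\mathbb Z\cap[0,n)$ and all $y\in I_t$. By (10), for large $K$,
$$\mathbb P(U_v^c)\le\sum_{s\le m}\frac ns\Big(1+\frac{3Qn^2}{s^2}\Big)e^{-(v+\frac14\log(n/s))^2}\le\frac QK\,e^{-v^2-v}.\tag{13}$$
Any interval of levels is a union of dyadic intervals, with at most two of each length $s<m$. So on $U_v$,
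$$f(t')-f(t)\ge-Ce^vK^{1/2}a\,\Big(\frac{t'-t}m+\Big(\frac{t'-t}m\Big)^{1/4}\Big).\tag{14}$$

First take $v=\frac1{200}\log(n/a)$, which tends to infinity, and $H=a(n/a)^{1/100}$. By (14) and $f(n)\le f(0)$, the path $\pi$ is $H$-regular with probability tending to $1$. Note that
$$H=o(n),\qquad H\,(H/n)^{1/32}=o(a).$$

Let $\mathcal Y=\{\gamma^z_{2m}:z\in I_m\}$. This set depends only on the layers $<2m$, and $\mathbb E[\#\mathcal Y]\le4QK^2$ by (4). By Proposition 3(ii), there is a deterministic $g=o(n)$ such that, with probability tending to $1$, some $y\in\mathcal Y$ satisfies $d_{\rm gr}(x_{3m},\gamma^y_{3m})\le g$.

Apply Proposition 5 on $[3m,n]$ to each $\gamma^y$, $y\in\mathcal Y$, conditionally on the layers $<2m$. With probability tending to $1$, there is $y\in\mathcal Y$ such that $d_{\rm gr}(x_J,\gamma^y_J)=o(a)$ for all but $o(n)$ levels $J\in[3m,n]$.

Let $\vartheta$ be an independent uniform integer in $[0,m)$. Put $j_0=3+\lceil1/\kappa\rceil$ and $J_j=\vartheta+jm$ for $j_0\le j<K$. With probability tending to $1$, none of these levels is exceptional. Then
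$$f(J_{K-1})-f(J_{j_0})\ge\Sigma_y-o(a),\qquad \Sigma_y:=\sum_{j=j_0}^{K-2}\big(d_{\rm fpp}(\gamma^y_{J_j},\gamma^y_{J_{j+1}})-cm\big).$$
The terms of $\Sigma_y$ involve only the layers $\ge2m$. Given $\vartheta$ and the earlier layers, they have the joint law of the centered variables $\tau(jm,(j+1)m)-cm$.

On $U_x$, (14) shows that the increments of $f$ over $[0,J_{j_0}]$ and $[J_{K-1},n]$ are at least $-CK^{1/2}ae^x$. So for large $K$, the event in (12) forces $\Sigma_y<-K^{\chi'}ae^x$ for some $y\in\mathcal Y$. By (13) and Lemma 6, its probability is at most
$$\frac{e^{-x^2}}{10}+\frac QKe^{-x^2-x}+\frac{4Q}{K^2}e^{-x^2-x}+o(1)\le e^{-x^2}.$$
This completes the proof of (12). ∎

**Corollary 8.** *Let $\varepsilon>0$. The following hold in the plane with overwhelming probability in $N$.*

*(i) We have $\tau(a,b)\le\mathbf c_0(b-a)+N^\varepsilon\sqrt{b-a}$ for all $-N\le a<b\le N$.*

*(ii) Every path from a line $t$ to a line $t'>t$ that stays within distance $N$ of $\gamma_0$ has weight at least $\mathbf c_0(t'-t)-N^\varepsilon\sqrt{t'-t}$.*

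*(iii) For every $m\le N$, some path from $\gamma_0$ to $\gamma_m$ in the layers $\ge0$ has weight at most $\mathbf c_0m+N^\varepsilon\sqrt m$.*

*Proof.* Apply Proposition 7 with $\chi$ close to $1/2$ and $e^x=N^{\varepsilon/3}$, and split intervals into dyadic ones. A union bound gives (i).

For (ii), Lemma 1 shows that the paths concerned stay between the vertical geodesics from $(\pm N^3,-N)$. On each line this leaves an interval of mean length $2N^3$, determined by the earlier layers. The union bound applies again.

For (iii), follow $\gamma$ for the first $\lceil2/\kappa\rceil$ steps. Cut the rest of $[0,m]$ into intervals $[a,b]$ with $b-a=\lfloor\kappa a\rfloor$, the last one possibly shorter. Optimal paths for these intervals lie in the layers $\ge0$, and $\sum\sqrt{b-a}\le C\sqrt m$. Now use (i) with $\varepsilon/2$. ∎

### 4.2 Proof of Theorem 3

We first work under $\mathbb P_q$ on the event $\{Y_r>0\}$, with $q,r\le n$. Define stopping times by $t_0=0$ and
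$$t_{i+1}=t_i+m_i,\qquad m_i=(r-t_i)\wedge\big(1\vee\lfloor n^{-\varepsilon}Y_{t_i}^{1/2}\rfloor\big),$$
until $r$ is reached.

If $m_i\ge2$, then $Y_{t_i}\ge n^{2\varepsilon}m_i^2$. Fix a vertex $x$ of line $t_i$ and apply Lemma 1 to the $\lfloor Y_{t_i}/3\rfloor$ trees on each side of $x$. With overwhelming probability, the paths of length at most $m_i/\kappa$ from $x$ in the layers $\ge t_i$ are the same as in the plane. Corollary 8 and a union bound, using $\mathbb E_qY_{t_i}=q$, give the following for all $i$ and $x$:

* $S(x;m_i)\ge\mathbf c_0m_i-n^\varepsilon\sqrt{m_i}$;
* $x$ is joined to $\gamma^x_{t_{i+1}}$ by a path of weight at most $\mathbf c_0m_i+n^\varepsilon\sqrt{m_i}$.

Both statements are trivial when $m_i=1$.

We now count the steps. Apart from the last one, a step with $Y_{t_i}\in[4^k,4^{k+1})$ has $m_i\ge2^{k-1}n^{-\varepsilon}$ and $k\le C\log n$. By (4), from such a state the process dies within $2^k$ generations with probability bounded below. So on $\{Y_r>0\}$, with overwhelming probability, there are at most $n^{2\varepsilon}$ such steps for each $k$, and at most $n^{3\varepsilon}$ steps in all.

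By the Cauchy–Schwarz inequality, $\sum_i n^\varepsilon\sqrt{m_i}\le n^{3\varepsilon}\sqrt r$. Hence the passage time from every vertex of line $0$ to line $r$ is within $n^{3\varepsilon}\sqrt r$ of $\mathbf c_0r$.

By (6) and (7), passing to $\mathcal T_n$ costs only a polynomial factor. So this property holds with overwhelming probability in all hulls $B_r^\bullet(\mathcal T_n)$, $r<d$. Taking $r=d-1$ gives $|F(\rho,o)|\le1+n^{3\varepsilon}\sqrt d$. By invariance under re-rooting, the expected number of pairs violating this bound is at most $6n^2$ times the probability that $(\rho,o)$ does. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 5 The variance constant

In this section we work in the layered plane. Say that a path has property $A(s)$ if it visits, in this order, vertices $v$ and $v'$ on lines $a'\in[-4s,-s]$ and $b'\in[s,4s]$ that are within distance $s^{3/4}$ of $\gamma_{a'}$ and $\gamma_{b'}$ respectively.

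**Lemma 9.** *Let $-a,b\in[n,2n]$ and let $s\le n$ be a power of two. With probability at least $1-Cs^{-1/256}$, every path from $\gamma_a$ to $\gamma_b$ of weight at most $\tau(a,b)+1$ has property $A(s)$.*

*Proof.* The property is trivial when $s\le n<2s$. It is enough to show that, for large $s$, property $A(s)$ implies $A(s/2)$ for all these paths outside an event of probability $Cs^{-1/256}$.

Assume the conclusions of Corollary 8 with $N=Cs$ and $\varepsilon=1/10$. Take the set $\mathcal B$ of Proposition 5 on $[-4s,4s]$, with $H=7s^{3/4}$ and $g=\lceil H/\kappa\rceil$, and assume that $\#\mathcal B\le s/20$. These assumptions fail with probability at most $Cs^{-1/256}$.

Let a path as in the statement have property $A(s)$. Its part from $v$ to $v'$ has weight at most $\tau(a',b')+2s^{3/4}+1$. Join $v$ to $\gamma_{a'}$ and $v'$ to $\gamma_{b'}$ by paths of length at most $s^{3/4}$. Then extend by optimal paths to $\gamma_{-4s}$ and $\gamma_{4s}$.

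The resulting path has weight at most $8\mathbf c_0s+6s^{3/4}$. By Corollary 8(ii), it is $H$-regular with $c=\mathbf c_0$, and its last visit to line $-4s$ is within distance $g$ of $\gamma_{-4s}$.

Proposition 5 gives levels $J\in[-3s/4,-s/2]$ and $J'\in[s/2,3s/4]$ at which the last visits are within distance $Cs^{3/4-1/128}\le(s/2)^{3/4}$ of $\gamma_J$ and $\gamma_{J'}$. The weight accumulated at the last visit to line $t$ is $\mathbf c_0(t+4s)+O(s^{3/4})$. So both visits belong to the part between $v$ and $v'$. ∎

**Proposition 10.** *Let $\beta=1/1280$. Then*
$$0\le\mathbb E\tau_n-\mathbf c_0n\le Cn^{1/2-\beta}.$$
*There is $\sigma\in(0,\infty)$ such that $\operatorname{Var}(\tau_n)/n\to\sigma^2$ and $(\tau_n-\mathbf c_0n)/\sqrt n$ converges in distribution to $\mathcal N(0,\sigma^2)$.*

*Proof.* For $-a,b\in[n,2n]$, consider the defect
$$\Delta=\tau(a,0)+\tau(0,b)-\tau(a,b)\in[0,4n].$$
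It is at most twice the distance from $\gamma_0$ to an optimal path. So $\mathbb P(\Delta>u)\le Cu^{-1/256}$ by Lemma 9. By Corollary 8, $\Delta\le n^{1/2+\varepsilon}$ with overwhelming probability. Together these bounds give
$$\mathbb E[\Delta^2]\le Cn^{1-2\beta}.\tag{15}$$
In particular $2\mathbb E\tau_n-\mathbb E\tau_{2n}\le Cn^{1/2-\beta}$. Telescoping over the scales $2^jn$ gives the bound on the mean.

Fix $m$. Split $[0,km]$ repeatedly into two nearly equal parts at multiples of $m$. Generation $j$ has at most $2^j$ intervals, of length comparable to $2^{-j}km$. Each of their defects is independent of all but a bounded number of the others. By (15), the difference
$$\tau_{km}-\sum_{i<k}\tau(im,(i+1)m)$$
has standard deviation at most
$$C\sum_{j:\,2^j\le k}2^{j/2}(2^{-j}km)^{1/2-\beta}\le C\sqrt{km}\;m^{-\beta}.$$
The summands $\tau(im,(i+1)m)$ are bounded, stationary and finitely dependent. Their sum therefore satisfies a central limit theorem, with variance $(\sigma_m^2+o(1))km$. Changing $n$ by less than $m$ changes $\tau_n$ by less than $m$. Letting $n\to\infty$ and then $m\to\infty$, we get the two convergences with $\sigma=\lim\sigma_m$.

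It remains to show that $\sigma>0$. Choose $w_1<w_2$ such that a weight is at most $w_1$, and at least $w_2$, each with probability at least some $p>0$. Let $\mathcal E$ be the set of edges carried by the cells $(i,0)$ with $|i|\le M$.

Apply Lemma 9 with a large fixed $s$. The part of the path from $v$ to $v'$ crosses layer $0$ and stays within distance $Cs$ of $\gamma_0$. So we can fix $M$ and $M'$ such that, for all large $n$ and $-a,b\in[n,2n]$, the following has probability at least $1/2$: we have $\#\mathcal E\le M'$, and every path from $\gamma_a$ to $\gamma_b$ of weight at most $\tau(a,b)+1$ uses an edge of $\mathcal E$.

Let $\tau^+$ be the passage time obtained by resampling the weights of $\mathcal E$ that are below $w_2$, conditioned to be at least $w_2$. Define $\tau^-$ symmetrically with $w_1$. Then $\tau^+\ge\tau(a,b)\ge\tau^-$. On the event above, an optimal path for $\tau^+$ either has original weight greater than $\tau(a,b)+1$, or uses $\mathcal E$. In both cases $\tau^+-\tau^-\ge w_2-w_1$.

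Given the unweighted layer $0$, the events that all weights of $\mathcal E$ are at least $w_2$, or all at most $w_1$, have probability at least $p^{\#\mathcal E}$. The conditional means of $\tau(a,b)$ on these events are those of $\tau^+$ and $\tau^-$. It follows that
$$\operatorname{Var}\big(\mathbb E[\tau(a,b)\mid\text{layer }0]\big)\ge p^{M'}(w_2-w_1)^2/16.$$
Finally the layers are independent, so
$$\operatorname{Var}(\tau_{3n})\ge\sum_{t=n}^{2n}\operatorname{Var}\big(\mathbb E[\tau_{3n}\mid\text{layer }t]\big)\ge n/C.\qquad∎$$

## 6 Geodesics of finite triangulations

From now on we bias the law of $\mathcal T_n$ by a constant multiple of $1/\deg(\rho)$, so that $\rho$ is a uniform vertex. The density is at most $6$, so Lemma 2 and Theorem 3 remain valid. The *height* of a vertex is its distance to $\rho$. A *geodesic* is a geodesic for either $d_{\rm gr}$ or $d_{\rm fpp}$.

Define a graph geodesic $\gamma=(v_k)_{0\le k\le d}$ as follows. Let $v_d=o$, choose $v_{d-1}$ uniformly among the neighbors of $o$ at height $d-1$, and then follow the vertical geodesic to $v_0=\rho$.

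The vertex $v_r$ is determined by this choice and by the triangulation outside $B_r^\bullet$. That triangulation is glued to the hull with a uniform rotation. So, given the hull, $v_r$ is uniform on its boundary, and we use it as the mark. Then $\gamma_t=v_{r-t}$.

By (2) and (B1), with probability tending to $1$, all vertices $z$ with
$$d_{\rm gr}(\rho,z)+d_{\rm gr}(z,o)\le d+o(R)$$
are within distance $o(R)$ of $\gamma$. By (1), this includes the vertices of every geodesic from $\rho$ to $o$.

Fix small $\eta,\delta,b>0$. For $r\ge R^{1/4}$, let $\Omega_r$ be the event that

* $d>r+\delta R$;
* the ball of radius $\delta R$ around $o$ has more than $bn+1$ vertices;
* the bound of Theorem 3 holds with $\varepsilon=10^{-6}$.

By (2) and (B1), the second condition has probability close to $1$ when $b$ is small. That ball is disjoint from the hull, so Lemma 2 applies on $\Omega_r$.

Since $n\le3r^{16}$, on $\Omega_r$ and for large $n$ we have, for all $x,y$,
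$$|F(x,y)|\le r^{0.0001}d_{\rm gr}(x,y)^{1/2},\qquad d_{\rm fpp}(x,y)\ge\mathbf c_0u-r^{0.0001}\sqrt u,\tag{16}$$
where $u$ is the difference between their heights. For the second bound, write $d_{\rm gr}(x,y)=u+z$ and use $\mathbf c_0z-n^\varepsilon\sqrt z\ge-n^{2\varepsilon}/(4\mathbf c_0)$.

### 6.1 Confluence below the fluctuation scale

**Proposition 11.** *There is $\varepsilon_0>0$ such that, for large $n$ and $r^{-0.499}\le\varepsilon\le\varepsilon_0$, the following holds on $\Omega_r$ outside an event of probability $C\varepsilon^{1/256}$.*

*Let $0\le k<k'\le(1-\eta)r$, and let $\pi$ be a geodesic whose ends are within distance $\varepsilon r$ of $v_k$ and $v_{k'}$. Then every interval of length $r^{0.997}$ contained in*
$$\big[(k\vee\eta r)+\varepsilon^{1/500}r,\ k'-\varepsilon^{1/500}r\big]$$
*contains a height $j$ such that $\pi$ passes within distance $r^{0.49}$ of $v_j$.*

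*Proof.* We treat $d_{\rm fpp}$. For $d_{\rm gr}$, replace the weights and $\mathbf c_0$ by $1$.

Let $k_1=\lfloor(1-\eta)r\rfloor$. Let $H_i=2^{-i}\varepsilon r$, stopping at the index for which $H_i\in[r^{0.501},2r^{0.501})$, and put $\ell_i=2(H_i/r)^{1/128}r$. Let $\mathcal B_i$ be the set of Proposition 5 for the heights in $[\eta r,k_1]$, with $H=10H_i$ and $g=\lceil H/\kappa\rceil$. By Markov's inequality and Lemma 2, we have $\#\mathcal B_i\le\ell_i/2$ for all $i$, outside an event of probability $C\varepsilon^{1/256}$.

Suppose that the ends of $\pi$ are within distance $H_i$ of $v_k$ and $v_{k'}$. Join them to these vertices, and extend by optimal paths to $\rho$ and $v_{k_1}$. By (16), we obtain a path from $v_{k_1}$ to $\rho$ of weight at most $\mathbf c_0k_1+5H_i$.

By (16) again, this path is $H$-regular, and its last visit to the line at height $k_1$ is within distance $g$ of $v_{k_1}$. At its last visit to the line at height $j$, it has accumulated weight $\mathbf c_0(k_1-j)+O(H_i)$. So this visit belongs to $\pi$ when $k+\ell_i\le j\le k'-\ell_i$.

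By Proposition 5, every interval of length $\ell_i$ in $[(k\vee\eta r)+\ell_i,\,k'-\ell_i]$ contains a height $j$ such that $\pi$ passes within distance $CH_i(H_i/r)^{1/32}$ of $v_j$. For small $\varepsilon_0$ this distance is at most $H_i/2$. We can thus repeat the argument with $i+1$ on a part of $\pi$, losing at most $2\ell_i$ heights at each end.

The total loss is at most $C\varepsilon^{1/128}r\le\varepsilon^{1/500}r$. At the last stage, $\ell_i\le r^{0.997}$ and $CH_i(H_i/r)^{1/32}\le r^{0.49}$. ∎

Set $G(k)=F(\rho,v_k)$.

**Corollary 12.** *In the setting of Proposition 11, the following also holds outside an event of probability $C\varepsilon^{1/256}$. If $z,z'\in\pi$ have heights $j\le j'$ in*
$$[3\eta r,(1-3\eta)r]\cap[k+2\varepsilon^{1/500}r,\ k'-2\varepsilon^{1/500}r],$$
*then*
$$F(z,z')=G(j')-G(j)+O(r^{0.499}).\tag{17}$$

*Proof.* The triangle inequality shows that $F$ is subadditive along graph geodesics and superadditive along first-passage geodesics. By (16), $F=O(r^{0.499})$ on pairs at distance $O(r^{0.997})$. Moving a vertex by distance $u$ changes $F$ by at most $2u$.

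First apply Proposition 11, with $\varepsilon=r^{-0.499}$, to a first-passage geodesic from $v_{k_1}$ to $\rho$. We get a set $\mathcal J$ of heights spanning $[2\eta r,(1-2\eta)r]$, with gaps of order $r^{0.997}$, at which this geodesic is within distance $r^{0.49}$ of $\gamma$. By (16) it visits these places in order. Hence
$$F(v_j,v_{j'})=G(j')-G(j)+O(r^{0.49})\qquad\text{for } j<j'\text{ in }\mathcal J.$$
If $j_-\le j\le j_+$, with $j_-$ and $j_+$ consecutive in $\mathcal J$, then
$$G(j_+)-F(v_j,v_{j_+})\le G(j)\le G(j_-)+F(v_{j_-},v_j).$$
So $G$ varies by $O(r^{0.499})$ across each gap. Now compare an arbitrary interval $[j,j']$ with the nearest intervals with ends in $\mathcal J$, one inside it and one containing it. Subadditivity gives (17) for pairs on $\gamma$ with heights in $[2\eta r,(1-2\eta)r]$.

For a general $\pi$, Proposition 11 gives vertices of $\pi$ within distance $r^{0.49}$ of $\gamma$, with gaps of order $r^{0.997}$. By what precedes, (17) holds for pairs of these vertices. Heights along $\pi$ are monotone up to $O(\varepsilon r)$, so each of $z,z'$ lies between two consecutive such vertices. The same comparison from inside and outside, using sub- or superadditivity along $\pi$, gives (17). ∎

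### 6.2 A tube of independent trees

Set $\lambda=1/2000$, $D=\lceil1/\kappa\rceil+1$ and
$$\varrho=\lfloor r^{1-\lambda}\rfloor,\quad Q=\lceil\varrho^2r^{\lambda/10}\rceil,\quad h=\lceil r^{1-\lambda/4}\rceil,\quad L=\lceil\log r\rceil.$$
Fix heights $3\eta r\le k<k'\le(1-3\eta)r$. Put $J=\lfloor(k'-k)/\varrho\rfloor$ and $t_j=r-k'+j\varrho$ for $-D\le j\le J$.

We select edges of the cylinder on the lines $t_j$, in this order. On line $t_j$, the descendants of the edges already selected form an arc containing $\gamma_{t_j}$, possibly reduced to this vertex. Select the $Q$ edges adjacent to this arc on each side. The trees of all these edges form a family $\mathbf t_0$ of $N=2Q(J+D+1)$ trees, which we call the *tube*.

On the last line, select $LN$ further edges immediately to the right. Their trees form $L$ families $\mathbf t_1,\dots,\mathbf t_L$ of $N$ trees each, which we call the *reservoir*.

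If the edges run out, select those that remain and complete the families with independent trees. The selection rule never looks inside a selected tree. So under $\mathbb P_q$, all these trees are i.i.d.

The construction *succeeds* if the edges never run out and all selected trees have height less than $h$. If it fails and $Y_{t_J+h}>0$, then some selected tree has height at least $h$. By (4) this has probability at most
$$(L+1)N/h^2\le r^{-\lambda/3}.$$
By Lemma 2, the construction succeeds on $\Omega_r$ outside an event of probability $Cr^{-\lambda/6}$.

For $0\le j<J$, let $\xi_j(\mathbf t)$ be the passage time from $\gamma_{t_j}$ to $\gamma_{t_{j+1}}$ in the union of $\gamma$ and the tube built from a family $\mathbf t$, minus $\mathbf c_0\varrho$. Edges whose weight is not carried by $\mathbf t$ receive weight $1$.

With overwhelming probability, none of the blocks of $Q$ trees is $2D\varrho$-crossable. In that case every path of length at most $\varrho/\kappa$ from $\gamma_{t_j}$ stays strictly inside the tube. To see this, prefix the path with the part of $\gamma$ starting on line $t_{j-D}$. Then $\xi_j(\mathbf t_0)=F(\gamma_{t_j},\gamma_{t_{j+1}})$.

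Combining this with (16), and with (17) for $\pi\subset\gamma$, we obtain
$$G(k')-G(k'-u)=\sum_{0\le j<\lfloor u/\varrho\rfloor}\xi_j(\mathbf t_0)+O(r^{0.4999}),\qquad0\le u\le k'-k.\tag{18}$$
This holds on $\Omega_r$ outside an event of probability $Cr^{-\alpha}$, for some $\alpha>0$.

The same construction can be run in the plane. It shows that, for an i.i.d. family $\mathbf t$, the variables $\xi_j(\mathbf t)$ can be coupled to equal $\tau(t_j,t_{j+1})-\mathbf c_0\varrho$ with overwhelming probability. The latter variables are finitely dependent, with a range depending only on $\kappa$. By Proposition 10 their variance is $O(\varrho)$, and their means add up to $O(J\varrho^{1/2-\beta})=o(\sqrt r)$. By Corollary 8, they are at most $r^{0.4999}$ in absolute value with overwhelming probability.

We deduce three facts for an i.i.d. family.

* **(T1)** The partial sums of the $\xi_j$ exceed $x\sqrt r$ in absolute value with probability at most $C(x^{-2}+r^{-1})$.
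* **(T2)** The partial sum processes, divided by $\sqrt r$ and with levels rescaled by $r$, are asymptotically equicontinuous.
* **(T3)** If $(k'-k)/r\to s$, then $\Sigma(\mathbf t):=\sum_{j<J}\xi_j(\mathbf t)$ satisfies $\Sigma(\mathbf t)/\sqrt r\to\mathcal N(0,\sigma^2s)$ in distribution.

Facts (T1) and (T2) follow from Kolmogorov's inequality and the invariance principle for triangular arrays, applied to each residue class of independent terms. For (T3), the plane sum exceeds $\tau(t_0,t_J)-\mathbf c_0J\varrho$ by a nonnegative variable of mean $o(\sqrt r)$, and Proposition 10 applies.

### 6.3 Tightness and the endpoints

Set $B_n(t)=R^{-1/2}G(\lfloor Rt\rfloor)$ for $0\le t\le d/R$.

**Proposition 13.**

*(i) For every $\delta>0$, the processes $B_n$ are asymptotically equicontinuous in probability on $[0,d/R-\delta]$.*

*(ii) Let $\delta>0$ and $\varepsilon_n\to0$. Consider all geodesics $\pi$ contained in the $\varepsilon_nR$-neighborhood of $\gamma$, and all $z,z'\in\pi$ at distance at least $\delta R$ from the ends of $\pi$, with heights $j\le j'$. Uniformly over these choices, in probability,*
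$$R^{-1/2}F(z,z')-\big(B_n(j'/R)-B_n(j/R)\big)\longrightarrow0.$$

*(iii) The difference $R^{-1/2}F(\rho,o)-B_n((d/R-\delta)^+)$ tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$.*

*Proof.* The ratio $d/R$ is tight. So with probability close to $1$, and with small enough parameters in the definition of $\Omega_r$, one of finitely many deterministic values $r\asymp R$ is such that $\Omega_r$ holds and
$$[\delta R/2,\ d-\delta R/2]\subset[3\eta r,(1-3\eta)r].$$
Corollary 12, applied to the part of $\pi$ below height $(1-\eta)r$, then gives (ii). Formula (18), (T2) and Lemma 2 give equicontinuity on $[\delta,d/R-\delta]$.

To treat the neighborhood of $0$, take $\eta=1/16$ and let $r\ge R^{1/4}$ be a power of two. By (18), (T1) and Lemma 2,
$$\mathbb P\Big(\Omega_r,\ \max_{r/4\le k\le r/2}|G(k)-G(r/4)|>x\sqrt r\Big)\le C(x^{-1}+r^{-\alpha})\qquad(x\geq1).$$
Choose $x=(R/r)^{1/4}$ and sum over $r\le4\delta'R$. For $k\le R^{1/4}$, use $|G(k)|\le k$. If $d>2\delta R$ and the last two conditions defining $\Omega_r$ hold, we find for small $\delta'$ that
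$$\max_{k\le\delta'R}|G(k)|\le C\delta'^{1/4}\sqrt R,$$
except with probability $C\delta'^{1/4}+o(1)$. Letting $\delta'\to0$ completes the proof of (i).

For (iii), exchange the roles of $\rho$ and $o$ to define a graph geodesic $(v'_k)$ and $G'(k)=F(o,v'_k)$. Let $\pi$ be a first-passage geodesic from $\rho$ to $o$. All three geodesics are within distance $o(R)$ of one another.

By Proposition 11, $\pi$ has vertices $z$ and $z'$ within distance $o(\sqrt R)$ of $v_j$ and $v'_{j'}$, for some $j,j'=\delta R+o(R)$. The two graph geodesics also come within distance $o(\sqrt R)$ of each other near their midpoints. Hence
$$d_{\rm gr}(\rho,z)+d_{\rm gr}(z,z')+d_{\rm gr}(z',o)=d+o(\sqrt R).$$
Using (i) and (ii), we obtain
$$F(\rho,o)=F(\rho,z)+F(z,z')+F(z',o)+o(\sqrt R)=G(d-j')+G'(j')+o(\sqrt R).$$
By (i) applied to $G'$, the term $R^{-1/2}G'(j')$ is small when $\delta$ is small. ∎

## 7 The white noise limit

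For each ordered pair $i\ne j$, define a geodesic $\gamma_n^{ij}$ and a process $B_n^{ij}$ as in Section 6, with $(\rho,o)=(x_i^n,x_j^n)$.

By (2) and Proposition 13, every subsequence has a further subsequence along which the marked spaces, the processes $B^{ij}_n$ and the variables $R^{-1/2}F(x_i^n,x_j^n)$ converge jointly. Call the limits $(\mathbf m_\infty,(X_i))$, $B^{ij}$ and $\Phi_{ij}$. We may assume that the convergence is almost sure and takes place in a common metric space.

By (B1), $\gamma_n^{ij}$ converges to $\Gamma^{ij}$. The process $B^{ij}$ is continuous on $[0,D^*(X_i,X_j))$ and vanishes at $0$. It tends to $\Phi_{ij}$ in probability at the right end of this interval.

For a segment $I=\Gamma^{ij}[a,b]$ in the interior of $\Gamma^{ij}$, set
$$\omega(I)=B^{ij}(b)-B^{ij}(a).$$
This depends only on $I$. Indeed, suppose that $I$ also lies in the interior of $\Gamma^{i'j'}$. Apply Proposition 13(ii), for both pairs, to the part of $\gamma_n^{i'j'}$ that converges to $I$. The two definitions agree on segments in the interior of $I$, and hence on $I$ by continuity.

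### 7.1 Exchanging trees

**Lemma 14.** *Let $0<a<b$ and $I=\Gamma^{12}[a,b]$. Condition on $(\mathbf m_\infty,(X_i))$ and on the values $\omega(I')$ for all segments $I'$ disjoint from $I$. On $\{D^*(X_1,X_2)>b\}$, the conditional law of $\omega(I)$ is $\mathcal N(0,\sigma^2(b-a))$.*

*Proof.* Fix $b'>b$. Take $(\rho,o)=(x_1^n,x_2^n)$, $r=\lfloor b'R\rfloor$ and $\eta$ small. When $d>r$, run the construction of Section 6.2 with $k=\lfloor aR\rfloor$ and $k'=\lfloor bR\rfloor$.

If it succeeds, choose $l$ uniformly in $\{1,\dots,L\}$ and exchange the families $\mathbf t_0$ and $\mathbf t_l$, tree by tree. Weights and marked vertices move with their cells. Glue the outside of the hull back in place, keeping $v_r$ fixed. In all other cases do nothing. Call the result $\mathcal T_n'$.

*The law is preserved.* The selection rule does not look inside the selected trees, and success is unaffected by permuting them. So for each $l$ the exchange is an involution. It preserves the number of vertices and the outside of the hull, including the choice of $v_{d-1}$. Since the selected trees have height less than $h=o(r)$, it also preserves the last layers, and in particular $Y_r=1$ and $\deg(\rho)$. The probability of a marked map is therefore unchanged, and the i.i.d. weights are merely permuted. Thus $\mathcal T_n'$, with its weights, its marks and its geodesic $\gamma$, has the same law as $\mathcal T_n$.

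Pass to a further subsequence along which the objects attached to both maps converge jointly. Write $\omega'$ for the limit coming from $\mathcal T_n'$.

*The fluctuation on $I$ is refreshed.* By (18) applied in $\mathcal T'_n$, the increment of $B_n^{12}$ over $[a,b]$ in that map is $R^{-1/2}\Sigma(\mathbf t_l)+o(1)$. Let $\varphi$ be bounded and continuous. Under $\mathbb P_q$ the families are i.i.d., so by (T3)
$$\frac1L\sum_{l=1}^L\varphi\big(R^{-1/2}\Sigma(\mathbf t_l)\big)\longrightarrow\mathbb E\,\varphi\big(\mathcal N(0,\sigma^2(b-a))\big)$$
in probability, uniformly in $q$. By Lemma 2, the same holds in $\mathcal T_n$ on $\{d>r+\delta R\}$, for every $\delta>0$.

The left side is the conditional expectation of $\varphi(R^{-1/2}\Sigma(\mathbf t_l))$ given the weighted and marked map $\mathcal T_n$. Therefore, on $\{D^*(X_1,X_2)>b'\}$, the variable $\omega'(I)$ has law $\mathcal N(0,\sigma^2(b-a))$ conditionally on $(\mathbf m_\infty,(X_i),\omega)$.

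*The Brownian map is unchanged.* Let $Z$ be the union of the selected cells and of the part of $\gamma$ between lines $t_{-D}$ and $t_J+h$. The vertices outside $Z$, with their incident weighted edges, are the same in both maps. An edge entering $Z$ does so at a vertex of a line, with the same level in both maps.

The vertical geodesic from any line vertex of $Z$ meets $\gamma$ within $h$ steps. So in either map, two line vertices of $Z$ at levels $t,t'$ are at distance between $|t-t'|$ and $|t-t'|+2h$. Consider the first and last visits of a graph geodesic to $Z$. This shows that graph distances between vertices outside $Z$ differ by at most $2h=o(R)$ in the two maps.

Each marked vertex lies outside $Z$ with probability tending to $1$. Indeed, a vertex of $Z$ is either within distance $o(R)$ of the segment, or lies in a slot whose boundary has diameter $o(R)$, is close to the segment, and separates the vertex from $\rho$. In the limit, $X_i$ would belong to $I$, or be separated from $X_1$ by a single point. Both are excluded by (B1).

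Hence the two limiting marked spaces coincide.

*The fluctuations away from $I$ are unchanged.* Let $I'$ be a segment in the interior of $\Gamma^{ij}$, disjoint from $I$. Cut it into pieces so short that slightly enlarged pieces have length less than $\kappa/4$ times their distance to $I$.

For large $n$, the part of $\gamma_n^{ij}$ corresponding to an enlarged piece lies outside $Z$, by the separation argument just given. Both distances between any two of its vertices are the same in the two maps, since optimal paths cannot reach $Z$. So this part is a graph geodesic of $\mathcal T_n'$. It lies within distance $o(R)$ of the geodesic from $x_i^n$ to $x_j^n$ in $\mathcal T'_n$, because its distances to these two vertices have changed by $o(R)$.

Proposition 13(ii), applied in both maps, shows that $\omega$ and $\omega'$ agree on each piece. Thus $\omega'(I')=\omega(I')$.

We have shown that $(\mathbf m_\infty,(X_i),\omega')$ has the property stated in the lemma on $\{D^*(X_1,X_2)>b'\}$. It has the same law as $(\mathbf m_\infty,(X_i),\omega)$. Let $b'\downarrow b$ to conclude. ∎

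### 7.2 Proof of Theorem 1

By symmetry, Lemma 14 holds for every pair $(i,j)$. Consider finitely many disjoint segments, each of the form $\Gamma^{ij}[a,b]$ with $a,b$ rational. Conditionally on $(\mathbf m_\infty,(X_i))$, their values under $\omega$ are independent centered Gaussian variables, with variances $\sigma^2$ times their lengths.

Since the geodesics $\Gamma^{ij}$ are unique, any two of them intersect in a segment, a point or the empty set. So a finite union of them splits into finitely many arcs with disjoint interiors, and each of these geodesics is a union of such arcs.

Approximate the arcs, or any finite subdivision of them, from inside by segments with rational parameters. The additivity and continuity of $\omega$ show that the family $(\omega(I))$ has the conditional law of $(\sigma W(I))$. Proposition 13(iii) then identifies $\Phi_{ij}$ with $\sigma W(\Gamma^{ij})$.

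The limit does not depend on the subsequence, and $\sigma>0$ by Proposition 10. This proves Theorem 1. It also proves the joint convergence of the processes $B_n^{ij}$ to $t\mapsto\sigma W(\Gamma^{ij}[0,t])$. ∎

### 7.3 Proof of Theorem 2

By Skorokhod's theorem, we may realize the convergence just proved almost surely, in a common metric space. We take the version of $W$ that is continuous along every $\Gamma^{ij}$.

Let $\eta:[0,T]\to\mathbf m_\infty$ be a geodesic with $T\ge2\delta$. By (B3) and the density of $(X_i)$, the segment $\eta[\delta/2,T-\delta/2]$ lies in the interior of some $\Gamma^{ij}$. By (B3) again, any geodesic close enough to $\eta$ is contained in this segment once end pieces of length $\delta$ are removed.

The set of geodesics of length at least $2\delta$ is compact. So there is a finite family of compact segments, each in the interior of some $\Gamma^{ij}$, such that every geodesic with end pieces of length $\delta$ removed lies in one of them. In particular, $[y,y']$ is unique and $W([y,y'])$ is continuous on $\mathcal I_\delta$.

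Take such a family for $\delta/2$, and fix $\varepsilon>0$. By compactness and Theorem 3, almost surely for large $n$, every geodesic of $\mathcal T_n$ is within $\varepsilon$ of a geodesic of $\mathbf m_\infty$. After end pieces of rescaled length about $\delta/2$ are removed, it lies within $3\varepsilon R$ of one of the finitely many corresponding geodesics $\gamma_n^{ij}$.

Proposition 13(ii) holds for every sequence $\varepsilon_n\to0$, and hence in the limit $n\to\infty$ followed by $\varepsilon\to0$. It shows that, uniformly over $(z,z')\in\mathcal I_\delta^n$, the value $R^{-1/2}F(z,z')$ is close to the corresponding increment of $B_n^{ij}$. That increment is close to $\sigma W([y,y'])$, for a pair $(y,y')\in\mathcal I_{\delta/2}$ close to $(z,z')$.

Finally, every limit point of pairs in $\mathcal I^n_\delta$ belongs to $\mathcal I_\delta$. The uniform continuity of $W$ on $\mathcal I_{\delta/2}$ allows us to replace $(y,y')$ by a nearest pair of $\mathcal I_\delta$. ∎
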